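\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\FF{\mathbb{F}}
\newcommand\Gm{\mathbb{G}_m}
\newcommand\A{\mathbf{A}}
\newcommand\oo{\mathfrak{o}}
\newcommand\OO{\mathfrak{O}}
\newcommand\fd{\mathfrak{d}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fS{\mathfrak{S}}
\newcommand\fM{\mathfrak{M}}
\newcommand\cB{\mathcal{B}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cN{\mathcal{N}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cT{\mathcal{T}}
\newcommand\cU{\mathcal{U}}
\newcommand\sa{\mathsf{a}}
\newcommand\sn{\mathsf{n}}
\newcommand\snb{\bar{\mathsf{n}}}
\newcommand\sw{\mathsf{w}}
\newcommand\Nm{\mathrm{N}}
\newcommand\dd{\,\mathrm{d}}
\newcommand\ve{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
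\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Tam}{Tam}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title[Theta functions and Ch\^atelet surfaces]{Theta functions and the strong Manin conjecture for Ch\^atelet surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rational points of bounded height on an arbitrary Ch\^atelet surface over an arbitrary number field are counted with a power saving in the error term. The leading constant is the one predicted by Peyre.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Let $k$ be a number field of degree $d$. Given a non-square $a\in k$ and a separable polynomial $f\in k[x]$ of degree $3$ or $4$, let $S$ be the Ch\^atelet surface with affine equation
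$$
y^2-az^2=f(x).
$$
By this we mean the usual smooth projective conic bundle model, which is recalled in \S\ref{s:torsor}. We suppose throughout that $S(k)\neq\emptyset$ and we write $r$ for the rank of $\Pic S$.

Let $H$ be the height attached to an adelic metric on the anticanonical bundle. We call $H$ \emph{admissible} if the metric is locally constant at the finite places and locally Lipschitz at the infinite places. For example, one may pull back the exponential height under the anticanonical morphism $S\to\PP^4$, using any norms at the infinite places. Our subject is the counting function
$$
N(B)=\#\{x\in S(k): H(x)\le B\}.
$$
According to Manin's conjecture \cite{FMT} one should have $N(B)\sim c_SB(\log B)^{r-1}$. The constant proposed by Peyre \cite{P95}, as amended by Batyrev and Tschinkel \cite{BaT}, is the positive number
\begin{equation}\label{eq:peyre}
c_S=\frac{\alpha^*(S)}{(r-1)!}\cdot\#H^1(k,\Pic\overline S)\cdot\omega_H\big(S(\A)^{\Br}\big).
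\end{equation}
Here $\A$ is the ad\`ele ring of $k$, $\omega_H$ is Peyre's Tamagawa measure, and $\alpha^*(S)$ is the integral of $e^{-\langle -K_S,y\rangle}$ over the dual of the effective cone, for the measure normalised by the dual lattice of $\Pic S$. The strong form of the conjecture asks for a full polynomial in $\log B$ and an error term which saves a power of $B$.

The earlier asymptotic formulae concern $k=\QQ$ and particular heights. When $a=-1$, de la Bret\`eche, Browning and Peyre \cite{BBP} dealt with totally split $f$, and de la Bret\`eche and Browning \cite{BB} showed that $N(B)\sim c_SB\log B$ if $f$ has an irreducible cubic factor. Other factorisations were treated by de la Bret\`eche and Tenenbaum \cite{BT} and by Destagnol \cite{Des}. The most general result is due to Woo \cite{Woo}. She obtains an asymptotic formula for all $a$ and $f$ over $\QQ$, with relative error $O((\log B)^{-10^{-10}})$, but does not identify the constant with \eqref{eq:peyre} in general. None of these papers saves a power of $B$. We shall prove the strong form of the conjecture with no restriction on $k$, $a$ or $f$.

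\begin{thm}\label{main}
There is a constant $\delta>0$, depending only on $d$, with the following property. For every Ch\^atelet surface $S$ over $k$ with $S(k)\ne\emptyset$, and every admissible height $H$, we have
$$
N(B)=B\,P(\log B)+O_{S,H}\big(B^{1-\delta}\big),
$$
where $P$ is a polynomial of degree $r-1$ with leading coefficient $c_S$.
\end{thm}

In the situation of \cite{BB} this reads $N(B)=c_SB\log B+c'B+O(B^{1-\delta})$ for some constant $c'$. By partial summation, the theorem continues the height zeta function of $S$ to $\Re s>1-\delta$, with a single pole at $s=1$. The exponent $\delta$ furnished by the proof is very small, and we make no claim about the true size of the error term.

Theorem \ref{main} rests on a count of points on an intersection of two quadrics in eight variables. Let $K=k[\theta]$ be an \'etale $k$-algebra of degree $4$, with $\theta$ integral, and let $\beta\in K^\times$. Put
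$$
V=k+k\theta,\quad E=k(\sqrt a),\quad M=K\otimes_kE,\quad Q(\xi)=\beta\,\Nm_{M/K}(\xi).
$$
Write $K=\prod_iK_i$ as a product of fields and $M=\prod_iM_i$ accordingly. We say that $i$ is \emph{split} if $M_i\cong K_i\times K_i$, and we let $m$ be the number of split indices.

For a $k$-vector space $W$ we write $W_\A=W\otimes\A$, and we let positive real numbers act on $W_\A$ by scaling the archimedean part $W_\infty$ only. An element $\mathbf h=(h_i)\in\RR_{>0}^m$ acts on $M_\A$ by scaling the two factors of each split $M_i$ by $h_i$ and $h_i^{-1}$. The sum we need is
$$
\cN(X;\Phi)=\sum_{\substack{\xi\in M^\times\\ Q(\xi)\in V}}\int_{\RR_{>0}^m}\Phi\Big(\frac{\mathbf h\xi}{\sqrt X}\Big)\dd^\times\mathbf h,
$$
where $\Phi$ is a Schwartz--Bruhat function on $M_\A$. Let $\widehat\oo_M$ be the profinite completion of the maximal order of $M$. For a positive integer $N$, we say that $\Phi$ has \emph{level} $N$ if it is supported on $M_\infty\times N^{-1}\widehat\oo_M$ and is invariant under translation by $N\widehat\oo_M$. We put
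$$
\|\Phi\|_A=\max_{|\nu|\le A}\sup_{\xi}\,(1+|\xi_\infty|)^A|\partial^\nu\Phi(\xi)|,
$$
the derivatives being taken along $M_\infty$. Finally, let $\ell(x)$ be the coefficient of $\theta^3$ in $x\in K$, let $\psi$ be the standard character of $\A/k$, and set $\psi_K=\psi\circ\ell$. Adelic vector spaces carry their Tamagawa measures.

\begin{thm}\label{mainN}
There is a constant $A$, depending only on $d$, such that the following holds. Let $\mathcal C\subset M_\A$ be compact and let $X\ge X_0>0$. If $\Phi$ has level $N$ and support in $\mathcal C$, then
$$
\cN(X;\Phi)=X^{2d}P_\Phi(\log X)+O\big(N^A\|\Phi\|_AX^{2d-\frac1{700}}\big).
$$
Here $P_\Phi$ is a polynomial of degree at most $m$, whose coefficients are linear in $\Phi$ and are $O(N^A\|\Phi\|_A)$. Its coefficient of degree $m$ is
$$
\fS(\Phi)=\int_{V_\A}\Big(\int_{M_\A}\Phi(\xi)\psi_K\big(xQ(\xi)\big)\dd\xi\Big)\dd x.
$$
The implied constants depend only on $k,\theta,a,\beta,\mathcal C$ and $X_0$.
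\end{thm}

This takes the place of the divisor sums over binary quartic forms which are used in the papers above. Those sums are estimated by the methods of Daniel \cite{Dan} and Heath-Brown \cite{HB}, in which the divisors near the square root are bounded rather than counted, so that only logarithms are saved. Leung and Pandey \cite{LP} recently overcame this obstacle for the divisor function along $x^4+y^4$. They prove an analogue of Theorem \ref{mainN} for $k=\QQ$, $K=\QQ(\zeta_8)$ and $M=K\times K$, by combining the two-dimensional delta method of \cite{LRV} with Rankin--Selberg theory. Theirs is the closest earlier work on the analytic side. In particular, the appearance of a binary cubic form in the exponential sums of \S\ref{s:equi} was observed by them.

We shall express $\cN(X;\Phi)$ as a period of a theta function on $\mathrm{SL}_2$ over $K$ and separate off the cusps, a strategy familiar from the work of Marklof \cite{Mar}. What remains is an equidistribution problem. We solve it by elementary means, using Jutila's overlapping fractions \cite{Jut} together with Munshi's device \cite{Mun} of factorable moduli. A far more general equidistribution theorem for products of $\mathrm{SL}_2$ has been sketched by Lindenstrauss, Mohammadi and Yang \cite{LMY}, but it is not used here. The torsors of \S\ref{s:torsor} go back to Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS}, and we describe them as in \cite[\S4]{BBP}. Our treatment of the leading constant follows Salberger \cite{Sal} and Peyre \cite{P98}.

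\section{Heights and local integrals}

Throughout the paper $A$ denotes a constant which depends only on $d$ and which may increase from one occurrence to the next. We use $\ve$ for an arbitrarily small positive number. Implied constants may depend on $\ve$ and on the fixed data.

Let $\oo$ be the ring of integers of $k$, and put $\OO=\oo[\theta]$ and $V_\oo=\oo+\oo\theta$. For a place $v$ of $k$ we extend the normalised absolute value $|\cdot|_v$ to $\overline{k_v}$, and we give $k_v$ the measure which is self-dual for $\psi$. Then $[W]=W_\A/W$ has volume $1$. When $v$ is finite, $\FF_v$ denotes the residue field and $q_v$ its order. We write $\langle t\rangle=\max\{1,t\}$.

Let $f_0$ be the characteristic polynomial of $\theta$. The four conjugates of an element $x$ of $K$ or $K_v=K\otimes k_v$ are written $x_1,\dots,x_4$, so that $\ell(x)=\sum_jx_j/f_0'(\theta_j)$. The pairing $\ell(xy)$ is non-degenerate, and $V$ is its own orthogonal complement. The map
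$$
\iota(x)=\ell(\theta x)-\ell(x)\theta
$$
induces isomorphisms $K/V\to V$ and $\OO/V_\oo\to V_\oo$, and we have
\begin{equation}\label{eq:iota}
\iota(x)_j=\sum_{l\ne j}\frac{\theta_l-\theta_j}{f_0'(\theta_l)}\,x_l .
\end{equation}
We call $\kappa\in K$ \emph{generic} if $\iota(\kappa)\in K^\times$. If $\kappa\notin V$ is not generic, then $\iota(\kappa)_j=0$ for some $j$, and this forces $\theta_j\in k$. By \eqref{eq:iota} there is then a decomposition
\begin{equation}\label{eq:degenerate}
K=K'\times k\quad\text{with}\quad\kappa\in V+(0\times k).
\end{equation}

Let $G=\mathrm{SL}_2$ and put
$$
\sn(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
\snb(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix},\quad
\sa(t)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\quad
\sw=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
$$
We abbreviate $\sa_X=\sa(X^{-1/2})\in G(K_\infty)$, and we let $\cK(N)\subset G(\widehat\oo_K)$ be the principal congruence subgroup modulo $N$. Put $n_i=[K_i:\QQ]$, so that $n_i\ge d$ and $\sum n_i=4d$.

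On $K_{i,\A}^2$ let $\|\cdot\|$ be the product of the maximum norms at the finite places, the Euclidean norms at the real places and the squared Hermitian norms at the complex places. For $g\in G(K_\A)$ and $x\in K_\A$, with components $g^{(i)}$ and $x^{(i)}$, we define
$$
\hgt_i(g)=\|(0,1)g^{(i)}\|^{-1},\quad \cH_i(g)=\max_{\gamma\in G(K)}\hgt_i(\gamma g),\quad D^{(i)}(x)=\|(1,x^{(i)})\|\ge1 .
$$
Their products over $i$ are written $\hgt$, $\cH$ and $D$. One checks that
\begin{equation}\label{eq:htw}
\hgt_i\big(\sw\sn(x)\sa(t)\big)=\frac{1}{|t^{(i)}|\,D^{(i)}(t^{-2}x)},\qquad
\hgt_i\big(\sw\sn(x)\sa_X\big)=\frac{X^{n_i/2}}{D^{(i)}(Xx)}.
\end{equation}

We recall some standard facts from reduction theory. If $\gamma,\gamma'\in G(K_i)$ have non-proportional bottom rows, then Hadamard's inequality and the product formula give
\begin{equation}\label{eq:repel}
\hgt_i(\gamma g)\hgt_i(\gamma'g)\le1 .
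\end{equation}
By Minkowski's theorem we have $\cH_i\ge c_*$ for some constant $c_*>0$. Hence, if $\hgt_i(g)<c_*$ for all $i$, the Bruhat decomposition provides $\kappa\in K$ such that
\begin{equation}\label{eq:bruhat}
\cH_i(g)=\hgt_i\big(\sw\sn(\kappa)g\big)\quad\text{for all } i.
\end{equation}
Finally, $\cH$ is right invariant under $\cK(1)$, and $\log\cH(gu)-\log\cH(g)\ll|u-1|$ for $u\in G(K_\infty)$ near the identity.

On grouping the places of the $K_i$ above each place of $k$, we may write $D=\prod_vD_v$ with $D_v(x)\asymp\prod_j\langle|x_j|_v\rangle$. For $x=u+u'\theta\in V_v$ put $\|x\|_v=\max\{|u|_v,|u'|_v\}$. Since the $\theta_j$ are distinct, we have
\begin{equation}\label{eq:two}
\max\{|x_j|_v,|x_l|_v\}\asymp\|x\|_v\qquad(x\in V_v,\ j\ne l).
\end{equation}
We call $v$ \emph{good} if it is finite, unramified over $\QQ$ and prime to the discriminant of $f_0$. At good places both of these relations are equalities. The constants in our local estimates are independent of $v$.

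\begin{lemma}\label{lem:int}
The following statements hold.
\begin{enumerate}
\item The function $D^{-\sigma}$ is integrable on $V_\A$ for $\sigma>\frac34$, and on $K_\A$ for $\sigma>2$. For good $v$ and $\sigma\ge1$ we have $\int_{V_v}D_v^{-\sigma}=1+O(q_v^{-2})$.
\item If $K=K'\times k$, and $D=D'D''$ correspondingly, then $D'^{\,-\sigma}$ is integrable on $V_\A$ for $\sigma>1$. Moreover $D''^{\,2}\ll D'$ on $V_\A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the integral over $V_v$ of $\prod_j\langle|x_j|_v\rangle^{-\sigma}$, where $j$ runs over $n\in\{3,4\}$ of the indices. By \eqref{eq:two}, all but at most one of the $|x_j|_v$ have order $\|x\|_v$. The set where $\|x\|_v\le R$ and $\min_j|x_j|_v\le R'$ has measure $O(RR')$. Thus the region $\|x\|_v>1$ contributes
$$
\ll\sum_{R>1}\ \sum_{1\le R'\le R}R^{1-(n-1)\sigma}R'^{\,1-\sigma},
$$
with $R,R'$ running over powers of $q_v$, or of $2$ if $v$ is infinite. Put $e=\min\{(n-1)\sigma-1,\,n\sigma-2\}$, which exceeds $1$ when $\sigma>3/n$. The sum then converges, and it is $O(q_v^{-e})$ for good $v$. This proves the assertions about integrals on $V_\A$ and $V_v$. On $K_\A$ the local integral at a finite place $w$ of $K_i$ is $1+O(q_w^{1-\sigma})$. The last inequality follows from \eqref{eq:two}.
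\end{proof}

The next estimate plays the r\^ole of Daniel's level of distribution result \cite{Dan}.

\begin{lemma}\label{lem:generic}
For fixed $\sigma>2$ and any $X\ge1$ we have
$$
\sum_{\substack{\kappa\in K/V\\ \kappa\ \mathrm{generic}}}\int_{V_\A}\hgt\big(\sw\sn(x+\kappa)\sa_X\big)^\sigma\dd x\ll X^{d(\sigma-2)}.
$$
\end{lemma}

\begin{proof}
Let $X_v=X$ for infinite $v$ and $X_v=1$ otherwise. By \eqref{eq:htw} the integral is
$$
X^{2d\sigma-2d}\prod_vJ_v(X_v\kappa),\qquad\text{where }J_v(\kappa)=\int_{V_v}D_v(x+\kappa)^{-\sigma}\dd x .
$$
Let $\kappa\in K_v$ and $\alpha=\iota(\kappa)$. We claim that
\begin{equation}\label{eq:Jv}
J_v(\kappa)\le C\,\big\langle\|\alpha\|_v\big\rangle^{-\sigma}\big\langle\min_j|\alpha_j|_v\big\rangle^{-\sigma}
\end{equation}
for a constant $C$. Take $y\in\kappa+V_v$ and suppose for instance that $|y_1|_v\ge\dots\ge|y_4|_v$. As $\iota(y)=\alpha$, \eqref{eq:iota} gives $\|\alpha\|_v\ll|y_1|_v$ and $|\alpha_1|_v\ll|y_2|_v$. By \eqref{eq:two}, the set of $y\in\kappa+V_v$ with $|y_3|_v,|y_4|_v\le R$ has diameter $O(R)$ and so measure $O(R^2)$. Since $\sigma>2$, the factor $\langle|y_3|_v\rangle^{-\sigma}$ has bounded integral over the region in question. Summing over the possible orderings proves \eqref{eq:Jv}. If $v$ is good and $\|\alpha\|_v\le1$ then $\kappa\in\OO_v+V_v$, and we have the sharper statement $J_v(\kappa)=J_v(0)=1+O(q_v^{-2})$.

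For generic $\kappa\in K$ write $\iota(\kappa)=\lambda\alpha$, where $\lambda\in k^\times$ and $\alpha\in V\cap K^\times$ runs over representatives of points of $\PP(V)$. Put
$$
h(\alpha)=\prod_v\|\alpha\|_v,\qquad t_v=|\lambda X_v|_v\|\alpha\|_v,\qquad e_v=\frac{\|\alpha\|_v}{\min_j|\alpha_j|_v}\asymp\frac{\|\alpha\|_v^4}{|\Nm_{K/k}\alpha|_v},
$$
with equality at good places. Then $\prod_vt_v=X^dh(\alpha)$ and $\prod_ve_v\asymp h(\alpha)^4$. Also $e_v\gg1$, and $e_v$ is a non-negative power of $q_v$ when $v$ is good. Since $\langle t\rangle=t\langle1/t\rangle$, we obtain
$$
\prod_vJ_v(X_v\kappa)\ll\big(X^dh(\alpha)\big)^{-\sigma}\prod_vC^{\mathbf 1_{t_v>1}}\langle1/t_v\rangle^{-\sigma}\langle t_v/e_v\rangle^{-\sigma}.
$$

Only $O(1)$ elements $\lambda$ have prescribed values of $t_v$ at all finite places and prescribed dyadic ranges for $t_v$ at the infinite places. The sum over $\lambda$ of the last product is therefore bounded by a constant times a product of local sums. The local sum is $1+O(q_v^{-\sigma})$ if $v$ is good and $e_v=1$. It is $O(1+\log e_v/\log q_v)$ at the other good places, and $O(\log2h(\alpha))$ at the finitely many remaining places. By the divisor bound the product is $O(h(\alpha)^\ve)$. Finally $\sum_\alpha h(\alpha)^{-\sigma+\ve}$ converges for small $\ve$, because $\PP^1(k)$ has $O(R^2)$ points of height at most $R$. The total is thus $O(X^{2d\sigma-2d-d\sigma})$.
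\end{proof}

\section{Preliminary steps}

We now start on Theorem \ref{mainN}. It suffices to treat functions of the shape $\Phi=\prod_i\Phi_i$, with $\Phi_i$ a function of level $N$ on $M_{i,\A}$. Indeed, a general $\Phi$ may be split according to the $N^{16d}$ classes of $N^{-1}\widehat\oo_M/N\widehat\oo_M$. Each piece may be expanded in a Fourier series on a fixed box in $M_\infty$ and multiplied by a fixed product of cut-off functions. After enlarging $\mathcal C$ and $A$, the estimates for the resulting product functions can be summed absolutely. Linearity of $P_\Phi$ follows from the asymptotic formula itself. We write
$$
\cB_i=N^A\|\Phi_i\|_A,\qquad\cB=\prod_i\cB_i\ll N^{4A}\|\Phi\|_{4A}.
$$

The binary quadratic space $(M_i,Q)$ over $K_i$ and the character $\psi_K$ give rise to the Weil representation $\omega$ of $G(K_{i,\A})$ on the Schwartz--Bruhat space of $M_{i,\A}$; see \cite{Weil} and \cite[\S1]{JL}. It satisfies
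$$
\omega(\sn(x))\Psi(\xi)=\psi_K(xQ(\xi))\Psi(\xi),\qquad\omega(\sa(t))\Psi(\xi)=\chi_{M_i/K_i}(t)|t|\Psi(t\xi),
$$
where $\chi_{M_i/K_i}$ is the id\`ele class character attached to $M_i/K_i$. The operator $\omega(\sw)$ is the Fourier transform for the bilinear form of $Q$. The representation commutes with the orthogonal group of $Q$, and the functional $\Psi\mapsto\sum_{\xi\in M_i}\Psi(\xi)$ is invariant under $G(K_i)$.

\begin{lemma}\label{lem:weil}
Let $u$ range over a fixed compact subset of $G(K_{i,\A})$. There is a fixed integer $N_0$ such that $\omega(u)\Phi_i$ has level $N_0N$ and $\|\omega(u)\Phi_i\|_{40d}\ll\cB_i$. Moreover $\Phi_i$ is fixed by $\cK(N_0N^4)$.
\end{lemma}

\begin{proof}
Choose $x_1$, with every local component equal to $0$ or $1$, so that the lower left entry of $\snb(-x_1)u$ is as large as possible at each place. This entry then lies in a fixed compact set of id\`eles. A matrix in $G$ with diagonal entries $e,e'$ and invertible lower left entry $c$ equals $\sn(\frac{e-1}c)\snb(c)\sn(\frac{e'-1}c)$. Hence
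$$
u=\snb(x_1)\sn(x_2)\snb(x_3)\sn(x_4),
$$
with the $x_j$ in a fixed compact set. Since $\snb(x)=\sw^{-1}\sn(-x)\sw$, the operator $\omega(u)$ is composed of four Fourier transforms and four multiplications by quadratic phases. Each of these multiplies the level by a fixed integer. Each also has the property that $\|\cdot\|_j$ of the image is $O(N^A\|\cdot\|_{2j+8d+1})$. This proves the first assertion.

In the same way, $\Phi_i$ is fixed by $\sn(x)$ and $\snb(x)$ for $x\in N_1\widehat\oo_{K_i}$, where $N_1$ is a fixed multiple of $N^2$. Every element of $\cK(N_1^2)$ is a product of a bounded number of these matrices. At places not dividing $N_1$ this follows from the factorisation above. At the other places such an element has the form $\snb(x')\sa(e)\sn(x'')$, where $e=1+xy$ and $N_1$ divides $x,y,x',x''$. One then uses the identity $\sa(e)=\snb(-y/e)\sn(x)\snb(y)\sn(-x/e)$.
\end{proof}

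Let $g\in G(K_{i,\A})$ and $\Psi=\omega(g)\Phi_i$. If $i$ is not split we put $\phi_i(g)=\sum_{\xi\in M_i}\Psi(\xi)$. If $i$ is split we put
$$
\phi_i(g)=\int_0^\infty\Big(\sum_{\xi,\xi'\in K_i}\Psi(h\xi,h^{-1}\xi')-h^{-n_i}I_+-h^{n_i}I_-\Big)\dd^\times h,
$$
where $I_+=\int\Psi(\xi,0)\dd\xi$ and $I_-=\int\Psi(0,\xi')\dd\xi'$. The functionals $I_\pm$ are invariant under every $\sn(x)$ and under $\sw$, so they do not depend on $g$. Thus $\phi_i$ is left invariant under $G(K_i)$ in both cases.

Write $\phi_i=\phi_i^*+\phi_i^0$, where $\phi_i^*$ is the contribution of the points of $M_i^\times$. Put $\phi_i^\dagger(g)=\Psi(0)$. Let $\epsilon_i=1$ if $i$ is split and $\epsilon_i=0$ otherwise.

\begin{lemma}\label{lem:theta}
The integral defining $\phi_i$ converges, and the following statements hold.
\begin{enumerate}
\item For real $t>0$ we have $\phi_i^0(\sa(t)g)=t^{n_i}\big(\phi_i^0(g)+2\epsilon_i\phi_i^\dagger(g)\log t\big)$.
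\item Both $\phi_i^0(g)$ and $\phi_i^\dagger(g)$ are $O\big(\cB_i\hgt_i(g)(1+|\log\hgt_i(g)|)\big)$.
\item If $\hgt_i(g)\ge c_*$ then $\phi_i^*(g)\ll\cB_i$.
\item The function $\phi_i$, and its first derivatives under right translation by $G(K_{i,\infty})$, are $O(\cB_i\cH_i^{1+\ve})$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $i$ is not split then $\phi_i^0=\phi_i^\dagger$ and (1) is clear. If $i$ is split, put
$$
u_+(h)=\sum_{\xi\in K_i}\Psi(h\xi,0)-h^{-n_i}I_+,
$$
and define $u_-$ similarly with the second variable. Then
$$
\phi_i^0(g)=\int_0^\infty\big(u_+(h)+u_-(1/h)-\Psi(0)\big)\dd^\times h .
$$
Poisson summation gives $u_\pm(h)\ll h$ for $h\le1$, while $u_\pm(h)-\Psi(0)\ll1/h$ for $h\ge1$. Hence this integral converges. By Lemma \ref{lem:weil} it is $O(\cB_i)$ for $g$ in a fixed compact set. Replacing $g$ by $\sa(t)g$ replaces $u_\pm(h)$ by $t^{n_i}u_\pm(th)$, and so (1) follows from Frullani's integral.

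There is a compact set $\mathcal D$ such that every $g$ can be written $\sa(\lambda)\sn(x)\sa(t)u$, with $\lambda\in K_i^\times$, $x\in K_{i,\A}$, $u\in\mathcal D$ and $t=\hgt_i(g)^{1/n_i}$. The functions $\phi_i^0$ and $\phi_i^\dagger$ are left invariant under $\sa(\lambda)\sn(x)$, which gives (2).

For (3) we have $t\gg1$, and the sums run over non-zero points of a fixed lattice scaled by $N^{-1}$. Lemma \ref{lem:weil} bounds $\phi_i^*(g)$ by a constant multiple of
$$
\cB_it^{n_i}\sum_\xi(1+t|\xi|)^{-40d}\quad\text{or}\quad
\cB_it^{n_i}\int_1^\infty\sum_{\xi,\xi'}(th|\xi|)^{-20d}(t|\xi'|/h)^{-10d}\dd^\times h
$$
in the non-split and split cases respectively, the range $h\le1$ being symmetrical. Both expressions are $O(N^A\cB_i)$.

The bound for $\phi_i$ in (4) follows on applying (2) and (3) to a translate $\gamma g$ of maximal height. A derivative of $\phi_i$ is the function obtained when $\Phi_i$ is replaced by its image under the Lie algebra. The latter acts by differential operators of order at most $2$ with coefficients of degree at most $2$, so the same bound applies.
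\end{proof}

Put $\phi=\prod_i\phi_i$ and $\phi^0=\prod_i\phi_i^0$.

\begin{lemma}\label{lem:period}
For $X\ge X_0$ we have $\cN(X;\Phi)\ll\|\Phi\|_0X^{2d+\ve}$ and
$$
\cN(X;\Phi)=X^{2d}\int_{[V]}\phi\big(\sn(x)\sa_X\big)\dd x+O(\cB X^{d+\ve}).
$$
\end{lemma}

\begin{proof}
We have
$$
\phi_i(\sn(x)\sa_X)=X^{-n_i/2}\sum_{\alpha\in K_i}R_i(\alpha)\psi_K(x\alpha).
$$
Here $R_i(0)\ll\cB_iX^\ve$ by Lemma \ref{lem:theta}(2), while for $\alpha\ne0$
\begin{equation}\label{eq:divisor}
R_i(\alpha)=\sum_{\xi\in M_i,\ Q(\xi)=\alpha}\int\Phi_i\Big(\frac{h\xi}{\sqrt X}\Big)\dd^\times h\ll\|\Phi_i\|_0X^\ve .
\end{equation}
The integral is to be omitted if $i$ is not split. To see the bound, note that in a non-zero term $\xi$ and $\alpha$ lie in fixed lattices, with $|\alpha|\ll X$, $X^{-1/2}\ll h\ll X^{1/2}$ and $|\xi|\ll X$. There are $O(X^\ve)$ choices for the ideal generated by $\xi$, and each has $O(X^\ve)$ generators of this size.

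Since $V$ is its own orthogonal complement, $X^{2d}$ times the integral in the lemma is $\sum_{\alpha\in V}\prod_iR_i(\alpha^{(i)})$. There are $O(X^{2d})$ non-zero terms with $\alpha\in K^\times$, and their sum is $\cN(X;\Phi)$. The remaining $\alpha$ lie on at most four lines over $k$, and so give only $O(X^d)$ non-zero terms.
\end{proof}

We can already describe the main term. We have $\sw\sn(x)\sa_X=\sa(X^{1/2})\sw\sn(Xx)$. Lemma \ref{lem:theta}(1) and a change of variables therefore show that
\begin{equation}\label{eq:mainterm}
\int_{V_\A}\phi^0\big(\sw\sn(x)\sa_X\big)\dd x=P_\Phi(\log X),
\end{equation}
where
$$
P_\Phi(u)=\int_{V_\A}\prod_i\big(\phi_i^0(\sw\sn(x))+\epsilon_i\,u\,\phi_i^\dagger(\sw\sn(x))\big)\dd x .
$$
By Lemmas \ref{lem:int}(1) and \ref{lem:theta}(2), the coefficients of $P_\Phi$ are given by absolutely convergent integrals and are $O(\cB)$. The coefficient of $u^m$ is the integral of $\prod_i\phi_i^\dagger(\sw\sn(x))$, which is $\fS(\Phi)$.

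\section{Equidistribution}\label{s:equi}

In this section we compare averages over $[V]$ with averages over $[K]$ for bounded functions. The following simple inequality will be applied twice.

\begin{lemma}\label{lem:fourier}
Let $\mu$ be a probability measure on a fixed compact real torus. Let $g$ be a function on the torus with $|g|\le1$ and Lipschitz constant at most $\Lambda$. Then for $R\ge1$ we have
$$
\int g\dd\mu-\int g(x)\dd x\ll\frac\Lambda R+\Big(\sum_{0<|\lambda|\le R}|\widehat\mu(\lambda)|^2\Big)^{1/2},
$$
where $\dd x$ has total mass $1$ and $\lambda$ runs over the dual lattice.
\end{lemma}

\begin{proof}
Fix a Schwartz function of integral $1$ whose Fourier transform is supported in the unit ball, and convolve $g$ with its rescaling to width $1/R$. This changes $g$ by $O(\Lambda/R)$ and removes all frequencies larger than $R$. Now apply Cauchy's inequality and Parseval's identity.
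\end{proof}

\begin{lemma}\label{lem:equi}
Let $X$ be sufficiently large and let $N\le X^{1/222}$ be a positive integer. Let $F$ be a function on $G(K)\backslash G(K_\A)/\cK(N)$ such that $|F|\le1$ and $|F(gu)-F(g)|\le|u-1|$ for all $g$ and all $u\in G(K_\infty)$. Then there exists $g_0\in G(K_\A)$, with $X^{-n_i/4}\le\hgt_i(g_0)\le X^{-n_i/6}$ for all $i$, such that
$$
\int_{[V]}F\big(\sn(x)\sa_X\big)\dd x=\int_{[K]}F\big(\sn(x)g_0\big)\dd x+O\big(X^{-1/222}\big).
$$
\end{lemma}

\begin{proof}
Put
$$
L=X^{1/222},\quad Y_1=X^{1/6}=L^{37},\quad Y_2=X^{1/2}L^4,\quad Y=Y_1Y_2=X^{2/3}L^4 .
$$
By the prime ideal theorem for the principal class and the unit theorem, there are $\gg Y_j^d/\log X$ pairwise non-associate prime elements of $\oo$ all of whose conjugates have modulus $\asymp Y_j$. None of them divides $N$. By the pigeonhole principle we may select a set $\cP_j$ of these primes, with
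$$
\#\cP_j\gg(Y_j/L^3)^d,
$$
any two of which are congruent modulo $N$ and differ by $O(Y_j/L)$. Let $\cQ$ be the set of products $q=p_1p_2$ with $p_j\in\cP_j$, and fix $q_0\in\cQ$. For every $q\in\cQ$ we then have $q\equiv q_0\pmod N$ and $q/q_0=1+O(1/L)$.

We begin by replacing the integral by a finite average. The left hand side is the mean value of $F_1(x)=F(\sn(Nx)_\infty\sa_X)$ on the torus $V_\infty/V_\oo$. This function has Lipschitz constant $O(LX)$. Let $\mu_1$ be the distribution of $b/q$, where $q$ is uniform in $\cQ$ and $b$ is uniform in $V_\oo/qV_\oo$. Then $\widehat\mu_1(\lambda)$ is the proportion of $q\in\cQ$ which divide $\lambda$ in the dual lattice. Take $R=L^2X$. A non-zero $\lambda$ with $|\lambda|\le R$ is divisible by only $O(1)$ of our primes, whence
$$
\sum_{0<|\lambda|\le R}|\widehat\mu_1(\lambda)|^2\ll\frac1{\#\cQ}\sum_{0<|\lambda|\le R}\widehat\mu_1(\lambda)\ll\frac{(R/Y)^{2d}}{\#\cQ}\ll\Big(\frac{L^{10}X^2}{Y^3}\Big)^d=L^{-2d}.
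$$
By Lemma \ref{lem:fourier} the left hand side is $\int F_1\dd\mu_1+O(1/L)$.

Let $V_q^*$ be the set of $b\in V_\oo/qV_\oo$ which are invertible in $\OO/q\OO$. Modulo a prime, the non-invertible elements lie on at most four lines. We may therefore take $b$ uniform in $V_q^*$, with a further error $O(1/Y_1)$.

Next we use the invariance of $F$. For $b\in V_q^*$ choose $b',e\in\OO$ with $eq+N^2bb'=1$. Then
$$
\sn\Big(\frac{Nb}q\Big)=\gamma\,\snb\Big(\frac{Nb'}q\Big)\sa(q),\qquad\gamma=\begin{pmatrix}e&Nb\\-Nb'&q\end{pmatrix}\in G(\OO).
$$
All of these matrices $\gamma$ are congruent modulo $N$. Let $u_0\in\cK(1)$ be the inverse of the finite component of one of them. The hypotheses on $F$ give
$$
F_1\Big(\frac bq\Big)=F_2\Big(\frac{b'}q\Big)+O\Big(\frac1L\Big),\qquad F_2(x)=F\big(\snb(Nx)_\infty\,\sa(q_0)_\infty\,\sa_Xu_0\big).
$$
As $\cK(N)$ is normal in $\cK(1)$, the function $F_2$ is defined on the torus $K_\infty/\OO$. It has Lipschitz constant $O(NY^2/X)=O(L^9X^{1/3})$. Its mean value is the integral on the right hand side of the lemma, with $g_0=\sw\,\sa(q_0)_\infty\sa_Xu_0$. This element satisfies $\hgt_i(g_0)\asymp(X^{1/6}L^4)^{-n_i}$, as required.

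Let $\mu_2$ be the distribution of $b'/q$ on $K_\infty/\OO$, and now take $R=L^{10}X^{1/3}$. By Lemma \ref{lem:fourier} it remains to prove that
\begin{equation}\label{eq:goal}
\sum_{0<|\lambda|\le R}|\widehat\mu_2(\lambda)|^2\ll L^{-2}.
\end{equation}
Let $\nu_j$ be the distribution of $\bar b/p$, where $p$ is uniform in $\cP_j$, $b$ is uniform in $V_p^*$, and $\bar b$ is the inverse of $b$ modulo $p$. The set $V_p^*$ is stable under multiplication by $(\oo/p\oo)^\times$. The Chinese remainder theorem therefore shows that $\mu_2=\nu_1*\nu_2$.

We estimate $\widehat\nu_2$ pointwise. Let $p\in\cP_2$ and $0<|\lambda|\le R$. Since $R=o(Y_2)$ we have $p\nmid\lambda$, so that $\lambda$ defines a non-trivial character of $\OO/p\OO$. This is a non-trivial character of $\oo/p\oo$ composed with a non-zero linear form on $\OO/p\OO$. The $b\in V_p^*$ on a given line contribute $\Nm p-1$ to the exponential sum if this form vanishes at $\bar b$, and $-1$ otherwise.

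The first possibility occurs for at most three lines, because the inverses of four pairwise non-proportional elements $b_1,\dots,b_4\in V_p^*$ are linearly independent. Indeed, a relation $\sum c_j\bar b_j=0$ gives $\sum_jc_j\prod_{l\ne j}b_l=0$. The left hand side has degree at most $3$ in $\theta$, so it vanishes identically as a binary cubic form. Evaluating at the zero of $b_j$ gives $c_j=0$. The exponential sum is thus $O(\Nm p)$. Since $\#V_p^*\gg(\Nm p)^2$, we conclude that $\widehat\nu_2(\lambda)\ll Y_2^{-d}$.

We estimate $\widehat\nu_1$ on average. The points $\bar b/p$ with $p\in\cP_1$ are distinct, and any two are at distance $\gg Y_1^{-2}\ge R^{-1}$. Each has mass $O(Y_1^{-2d}/\#\cP_1)$. The large sieve inequality in dimension $4d$ (see \cite{Hux}) therefore gives
$$
\sum_{|\lambda|\le R}|\widehat\nu_1(\lambda)|^2\ll R^{4d}\sum_x\nu_1(\{x\})^2\ll\frac{R^{4d}}{Y_1^{2d}\,\#\cP_1}.
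$$
Hence the sum in \eqref{eq:goal} is
$$
\ll\Big(\frac{R^4L^3}{Y^2Y_1}\Big)^d=\Big(\frac{L^{35}}{Y_1}\Big)^d=L^{-2d},
$$
and the lemma follows.
\end{proof}

\section{Contribution of the cusps}

We now finish the proof of Theorem \ref{mainN}. We may assume that $X$ is large and that $N_0N^4\le X^{1/222}$. Otherwise the theorem follows, on increasing $A$, from the first bound in Lemma \ref{lem:period} and the bound for the coefficients of $P_\Phi$.

Put $\Delta=X^{1/666}$. Let $\varsigma:\RR_{>0}\to[0,1]$ be a fixed smooth function which is $1$ on $(0,1]$ and $0$ on $[2,\infty)$. We write
$$
\phi=\phi^\flat+\phi^\sharp,\qquad\phi^\flat=\phi\cdot\varsigma(\cH/\Delta).
$$
By Lemmas \ref{lem:weil} and \ref{lem:theta}(4), Lemma \ref{lem:equi} applies to a fixed multiple of $\phi^\flat/(\cB\Delta^2)$, with $N_0N^4$ in place of $N$. Since $\Delta^2X^{-1/222}=\Delta^{-1}$, this gives
$$
\int_{[V]}\phi^\flat(\sn(x)\sa_X)\dd x=\phi^0(g_0)-\int_{[K]}\phi^\sharp(\sn(x)g_0)\dd x+O(\cB\Delta^{-1}).
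$$
Here $\phi^0(g_0)\ll\cB X^{-2d/3+\ve}$ by Lemma \ref{lem:theta}(2). Moreover
\begin{equation}\label{eq:sharp}
\phi^\sharp\ll\cB\,\Delta^{-1}\cH^{2+\ve},
\end{equation}
since $\phi^\sharp$ vanishes unless $\cH>\Delta$. By \eqref{eq:bruhat}, \eqref{eq:htw} and Lemma \ref{lem:int}(1) we have
$$
\int_{[K]}\cH(\sn(x)g_0)^{2+\ve}\dd x\le\int_{K_\A}\hgt(\sw\sn(x)g_0)^{2+\ve}\dd x\ll\hgt(g_0)^{-\ve}.
$$
Consequently
\begin{equation}\label{eq:flat}
\int_{[V]}\phi^\flat(\sn(x)\sa_X)\dd x\ll\cB X^\ve\Delta^{-1}.
\end{equation}

We turn to $\phi^\sharp$. For $x\in V_\A$ write $g_x=\sw\sn(x)\sa_X$, and define the major arcs
$$
\fM=\{x\in V_\A:D(Xx)\le X^{d/4}\}.
$$
On $\fM$ we have $\hgt_i(g_x)\ge X^{d/4}$ for all $i$, by \eqref{eq:htw}. Hence $\fM$ injects into $[V]$, by \eqref{eq:repel}. For $x\in\fM$, Lemma \ref{lem:theta} gives
$$
\phi^\sharp(\sn(x)\sa_X)=\phi(g_x)=\phi^0(g_x)+O\big(\cB X^{-d/4+\ve}\hgt(g_x)\big).
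$$
By \eqref{eq:htw} and Lemma \ref{lem:int}(1) we have $\int_{V_\A}\hgt(g_x)\dd x\ll1$ and
\begin{equation}\label{eq:tail}
\int_{V_\A\setminus\fM}\hgt(g_x)\prod_i\big(1+|\log\hgt_i(g_x)|\big)\dd x\ll X^\ve\int_{D>X^{d/4}}D(x)^{-1+\ve}\dd x\ll X^{-d/17}.
\end{equation}
In view of \eqref{eq:mainterm}, the major arcs contribute $P_\Phi(\log X)+O(\cB X^{-d/17})$.

For each remaining point $x$ choose $\kappa$ as in \eqref{eq:bruhat}, with $g=\sn(x)\sa_X$. Then $\cH(g)\le X^{2d}$, so that $\phi^\sharp(g)\ll\cB X^\ve\cH(g)$. We can alter $\kappa$ by any element of $V$ by changing the representative $x\in V_\A$. There are three possibilities.

If $\kappa\in V$ we may arrange that $\kappa=0$. These points contribute $O(\cB X^{-d/17+\ve})$, by \eqref{eq:tail}.

The points with generic $\kappa$ contribute $O(\cB X^\ve\Delta^{-1})$, by \eqref{eq:sharp} and Lemma \ref{lem:generic}.

In the last case, \eqref{eq:degenerate} allows us to suppose that $K=K'\times k$ and $\kappa=(0,\kappa'')$ with $\kappa''\ne0$. There are at most four such decompositions. We use primes and double primes for the two factors. Then
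$$
1\ll\cH'(g)=\frac{X^{3d/2}}{D'(Xx)}.
$$
Hence \eqref{eq:repel} and Lemma \ref{lem:int}(2) give
$$
\cH''(g)\le\frac1{\hgt''(g_x)}=\frac{D''(Xx)}{X^{d/2}}\ll\frac{D'(Xx)^{1/2}}{X^{d/2}}\ll X^{d/4}.
$$
By Lemma \ref{lem:int}(2) again, these points contribute
$$
\ll\cB X^{d/4+\ve}\int_{V_\A}\Big(\frac{X^{3d/2}}{D'(Xx)}\Big)^{1+\ve}\dd x\ll\cB X^{-d/5}.
$$

Combining these estimates with \eqref{eq:flat}, we find that the integral in Lemma \ref{lem:period} is $P_\Phi(\log X)+O(\cB X^{-1/666+\ve})$. This establishes Theorem \ref{mainN}.

\section{Passage to the universal torsors}\label{s:torsor}

We return to the surface $S$. After a linear change of variables, the binary quartic form attached to $f$ can be written as $c\,\Nm_{K/k}(\alpha)$ for $\alpha\in V$, where $c\in k^\times$ and $K=k[\theta]$ is as in \S\ref{s:intro}. The surface $S$ is the quotient of
$$
\big\{(\alpha,z,t)\in V\times E\times\mathbb A^1:\ \Nm_{E/k}(z)=ct^2\Nm_{K/k}(\alpha),\ \alpha\ne0,\ (z,t)\ne0\big\}
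$$
by the action $(\alpha,z,t)\mapsto(\lambda\alpha,\lambda'\lambda^2z,\lambda't)$ of $\Gm^2$. Here vector spaces are regarded as affine spaces over $k$. The group $\Pic\overline S$ is free of rank $6$. It is generated by ten curves, namely the eight components of the singular fibres and the two sections $t=0$. Let $S^\circ$ be the complement of these curves. Since $E$ is a field, at most four rational points lie outside $S^\circ$.

Let $(\beta,\zeta)\in K^\times\times E^\times$ satisfy $\Nm_{E/k}\zeta=c\,\Nm_{K/k}\beta$. Such a pair exists. Indeed, a point of $S^\circ(k)$ provides one, while any other rational point forces $K$ to have a factor $k$, in which case $\Nm_{K/k}$ is surjective. On the ten-dimensional space $W=M\times E$, with points $y=(\xi,\tau)$, put
$$
\alpha=Q(\xi),\qquad z=\zeta\,\Nm_{M/E}(\xi)\,\tau^2,\qquad t=\Nm_{E/k}(\tau).
$$
Let $\cU\subset W$ be the open set where $\alpha\ne0$ and $(z,t)\ne0$. Let $\cT=\cT_{\beta,\zeta}\subset\cU$ be defined by $\alpha\in V$, or equivalently by the vanishing of
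$$
Q_0=\ell(Q(\xi)),\qquad Q_1=\ell(\theta Q(\xi)).
$$
Our formulae define a morphism $\pi:\cT\to S$. At most one conjugate of $\alpha$ vanishes at a point of $\cT$, and so $\dd Q_0$ and $\dd Q_1$ are independent along $\cT$. Let $\varpi=\dd\xi\dd\tau/(\dd Q_0\dd Q_1)$ be the Leray form.

Let $T$ be the group of invertible pairs $(\xi,\tau)$ for which $\Nm_{M/K}(\xi)$ is a scalar $\lambda$ and $\Nm_{M/E}(\xi)\tau^2=\lambda^2\Nm_{E/k}(\tau)$. It acts by multiplication on the fibres of $\pi$, and it multiplies $\varpi$ by the character $\chi=\lambda^2\Nm_{E/k}(\tau)$.

Over $\overline k$ the space $W$ has coordinates $\xi_1^\pm,\dots,\xi_4^\pm,\tau^\pm$, in which
$$
\alpha_j=\beta_j\xi_j^+\xi_j^-,\qquad z^\pm=\zeta^\pm(\tau^\pm)^2\prod_j\xi_j^\pm,\qquad t=\tau^+\tau^- .
$$
In these coordinates $T$ is given by $\xi_j^+\xi_j^-=\lambda$ and $\tau^+\prod_j\xi_j^+=\lambda^2\tau^-$. Thus $T$ is a torus of dimension $6$.

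\begin{lemma}\label{lem:torsor}
Each $\cT_{\beta,\zeta}$ is a universal torsor over $S$ under $T$, and every universal torsor has this form. Under the resulting identification $\widehat T=\Pic\overline S$, the anticanonical class is $\chi$, and the effective cone is generated by the weights of the ten coordinates.
\end{lemma}

\begin{proof}
The surface $\overline S$ is covered by open sets on which three of the $\alpha_j$ and one of $t,z^+,z^-$ do not vanish. By symmetry we may consider the set where $\alpha_1\alpha_2\alpha_3\ne0$ and $t\ne0$ (resp.\ $z^+\ne0$). Above it, the six coordinates $\xi_1^-,\xi_1^+,\xi_2^+,\xi_3^+,\tau^+$ and $\tau^-$ (resp.\ $\xi_4^+$) are invertible, and their weights form a basis of $\widehat T$.

The slice where these six coordinates equal $1$ maps isomorphically onto our open set. Indeed, on normalising $\alpha_1=\beta_1$ and $t=1$ (resp.\ $z^+=\zeta^+$), we recover $\xi_2^-,\xi_3^-$ from $\alpha_2,\alpha_3$. We then recover $\xi_4^\pm$ from $z^\pm$ (resp.\ $\xi_4^-,\tau^-$ from $\alpha_4,t$). Hence $\pi$ is a $T$-torsor. The coordinates vanish simply along the preimages of the ten curves. So the type $\widehat T\to\Pic\overline S$ is independent of $(\beta,\zeta)$ and is surjective. It is therefore an isomorphism.

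The homomorphism $(\xi,\tau)\mapsto(\Nm_{M/K}\xi,\ \Nm_{M/E}(\xi)\tau^2/\Nm_{E/k}\tau)$ identifies the quotient of $R_{M/k}\Gm\times R_{E/k}\Gm$ by $T$ with
$$
\{(\beta',\zeta'):\Nm_{K/k}\beta'=\Nm_{E/k}\zeta'\}/\{(\lambda,\lambda^2)\}.
$$
By Hilbert's Theorem 90, every class in $H^1(k,T)$ comes from a rational pair $(\beta',\zeta')$. Multiplication by a geometric preimage of this pair is an isomorphism $\cT_{\beta\beta',\zeta\zeta'}\to\cT_{\beta,\zeta}$ over $\overline S$. Thus our family contains all twists of $\cT_{\beta,\zeta}$.

The complement of $\cT$ in the affine variety $Q_0=Q_1=0$ has dimension $6$. This variety is therefore a normal complete intersection of dimension $8$, and every regular function on $\cT$ is a polynomial in the coordinates. This gives the effective cone.

Finally, let $\varpi_T$ be an invariant volume form on $T$. We can write
\begin{equation}\label{eq:forms}
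\varpi=\varpi_T\wedge\pi^*\sigma(y)
\end{equation}
at each $y\in\cT$, with $\sigma(y)$ a non-zero element of the fibre of the canonical bundle at $\pi(y)$. We have $\sigma(uy)=\chi(u)\sigma(y)$ for $u\in T$. Pairing with $\sigma$ therefore identifies local sections of the anticanonical bundle with functions of weight $\chi$.
\end{proof}

We shall use the following results of Colliot-Th\'el\`ene and Sansuc \cite{CS}; see also \cite[\S\S5.3 and 6.1]{Sko}. Up to isomorphism, only finitely many universal torsors have adelic points. Each rational point of $S$ lifts to exactly one of them. An adelic point lifts to one of them if and only if it belongs to $S(\A)^{\Br}$, and it then lifts to exactly $\#\Sha^1(k,T)$ of them. We also need Ono's formula \cite{Ono} for the Tamagawa number,
\begin{equation}\label{eq:ono}
\Tam(T)=\frac{\#H^1(k,\widehat T)}{\#\Sha^1(k,T)}.
\end{equation}

Let $T^+\subset T(k_\infty)$ be the group generated by the images of $\RR_{>0}$ under the cocharacters of $T$ defined over $k$. Its elements are the transformations
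$$
u:(\xi,\tau)\mapsto(\sqrt X\,\mathbf h^{-1}\xi,\ \sqrt Y\tau),\qquad X,Y>0,\quad\mathbf h\in\RR_{>0}^m .
$$
In particular $r=m+2$, and the id\`ele norm of $\chi(u)$ is $|\chi(u)|=(X^2Y)^d$. The logarithms of the norms of characters identify $T^+$ with $\mathrm{Hom}(\Pic S,\RR)$. We give $T^+$ the corresponding measure, which is $\dd u=c_1\dd^\times X\dd^\times Y\dd^\times\mathbf h$ for some $c_1>0$. Then $T(\A)=T(\A)^1\times T^+$, and by definition $\Tam(T)$ is the volume of the compact group $T(\A)^1/T(k)$.

By Lemma \ref{lem:torsor}, the dual of the effective cone is given by $X,Y\ge1$ and $X^{-1/2}\le h_i\le X^{1/2}$. Hence
\begin{equation}\label{eq:alpha}
\alpha^*(S)=c_1\int_1^\infty\!\!\int_1^\infty\frac{(\log X)^m}{(X^2Y)^d}\dd^\times X\dd^\times Y=\frac{c_1\,m!}{d\,(2d)^{m+1}}.
\end{equation}

Fix a height $H_0$ whose metric agrees with that of $H$ at the finite places and is smooth at the infinite places. Let $\cT$ be one of our torsors, with $\cT(\A)\ne\emptyset$. For $y\in\cT(\A)$ put $\mathbf H(y)=\prod_v\|\sigma(y_v)\|_v$, using the dual metric on the canonical bundle. Then $\mathbf H(uy)=|\chi(u)|\mathbf H(y)$ for $u\in T(\A)$, and $\mathbf H(y)=H_0(\pi(y))$ for $y\in\cT(k)$.

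For almost all $v$, the volume of $\cT(\oo_v)$ with respect to $|\varpi|_v$ is
\begin{equation}\label{eq:volT}
\vol\cT(\oo_v)=\frac{\#T(\FF_v)}{q_v^6}\cdot\frac{\#S(\FF_v)}{q_v^2}=1+O(q_v^{-2}).
\end{equation}
Indeed, the terms of order $q_v^{-1}$ in the two factors are given by the trace of Frobenius on $\Pic\overline S$, with opposite signs. So $|\varpi|=\prod_v|\varpi|_v$ defines a measure on $\cT(\A)$. In what follows, smooth means locally constant at the finite places.

\begin{lemma}\label{lem:unfold}
For every sufficiently large finite set of places $\Sigma$ there is a smooth compactly supported function $\Omega_\Sigma\ge0$ on $\prod_{v\in\Sigma}\cT(k_v)$ such that $\Omega=\Omega_\Sigma\otimes\prod_{v\notin\Sigma}\mathbf 1_{\cT(\oo_v)}$ has the following properties.
\begin{enumerate}
\item For all $y\in\cT(\A)$ we have $\sum_{\gamma\in T(k)}\int_{T^+}\Omega(u^{-1}\gamma y)\dd u=1$.
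\item For any continuous function $F$ on $S(\A)$ we have
$$
\int_{\cT(\A)}\frac{\Omega\cdot(F\circ\pi)}{\mathbf H}\,|\varpi|=\Tam(T)\int_{\pi(\cT(\A))}F\dd\omega_{H_0}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal F$ be a relatively compact measurable fundamental domain for $T(k)$ in $T(\A)^1$. Take $\Sigma$ so large that, outside $\Sigma$, the components of $\mathcal F$ lie in $T(\oo_v)$, and the torsor, the volume forms and the metric come from smooth models.

For $v\notin\Sigma$, Lang's theorem and the properness of $S$ show that every $T(k_v)$-orbit in $\cT(k_v)$ meets $\cT(\oo_v)$ in exactly one $T(\oo_v)$-orbit. For $v\in\Sigma$ the map $\pi$ is open on $\cT(k_v)$ and has compact image. So there is a non-negative smooth function of compact support with positive integral along each orbit, and we may divide it by this integral. In this way we obtain a function $\Omega_1$ of the required shape with $\int_{T(\A)}\Omega_1(uy)\dd u=1$ for all $y$. Then $\Omega(y)=\int_{\mathcal F}\Omega_1(uy)\dd u$ satisfies (1).

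By \eqref{eq:forms}, the measure $|\varpi|_v/\|\sigma\|_v$ is invariant under $T(k_v)$, and its quotient by $|\varpi_T|_v$ is Peyre's local measure. The convergence factors in the Tamagawa measure on $T(\A)$ are the inverses of those in $\omega_{H_0}$, both being formed from $L(s,\Pic\overline S)$. Since $\int_{T(\A)}\Omega(uy)\dd u=\Tam(T)$, integration along the fibres gives (2).
\end{proof}

\section{Analysis of $Z(s)$}

Let $\rho$ be a smooth real function on $S(k_\infty)$, with $|\rho|$ bounded by a fixed constant. Write $\|\rho\|_A$ for $1$ plus its $C^A$-norm. In this section we study
$$
Z(s)=\sum_{x\in S^\circ(k)}H_\rho(x)^{-s},\qquad H_\rho=e^\rho H_0,
$$
keeping track of the dependence on $\rho$. We have $Z=\sum_\cT Z_\cT$, where $Z_\cT$ is the contribution of $\pi(\cT(k))$ and the sum is over the finitely many universal torsors with adelic points.

Fix $\cT$. Choose $\Sigma$ as in the proof of Lemma \ref{lem:unfold}, and so large that all $v\notin\Sigma$ are good and $2,a,\beta,\zeta$ are units at them. Put $\Psi_s=\Omega\cdot(e^{\rho\circ\pi}\mathbf H)^{-s}$. The points of $\cT(k)$ above $S^\circ$ are those with $\xi\in M^\times$ and $\tau\in E^\times$. Lemma \ref{lem:unfold}(1) therefore gives
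\begin{equation}\label{eq:ZT}
Z_\cT(s)=c_1\iiint(X^2Y)^{-ds}\sum_{\substack{\xi\in M^\times\\ Q(\xi)\in V}}\ \sum_{\tau\in E^\times}\Psi_s\Big(\frac{\mathbf h\xi}{\sqrt X},\frac\tau{\sqrt Y}\Big)\dd^\times\mathbf h\dd^\times X\dd^\times Y,
\end{equation}
whenever the right hand side converges absolutely.

We extend the $\Sigma$-components of $\Omega$, $\log\mathbf H$ and $\rho\circ\pi$ smoothly to a neighbourhood of $\cT$ in $\cU$, using a fixed smooth retraction at the infinite places. We cut off the extension of $\Omega_\Sigma$ so that it has compact support in the part of this neighbourhood where $\dd Q_0$ and $\dd Q_1$ are independent. This gives a smooth function $\Psi_{s,\Sigma}$ on $\prod_{v\in\Sigma}W_v$, which is entire in $s$.

For $v\notin\Sigma$ let $W(\oo_v)$ be the maximal order of $M_v\times E_v$. Let $\cU(\oo_v)$ be the subset on which neither $\alpha$ nor $(z,t)$ vanishes modulo $v$. For a square-free ideal $\fd$ coprime to $\Sigma$, put
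$$
\Psi_{s,\fd}=\Psi_{s,\Sigma}\otimes\prod_{v\mid\fd}\mathbf 1_{W(\oo_v)\setminus\cU(\oo_v)}\otimes\prod_{v\notin\Sigma,\ v\nmid\fd}\mathbf 1_{W(\oo_v)}.
$$
Let $Z_{\cT,\fd}(s)$ be the right hand side of \eqref{eq:ZT} with $\Psi_{s,\fd}$ in place of $\Psi_s$. M\"obius inversion gives
\begin{equation}\label{eq:moebius}
Z_\cT(s)=\sum_\fd\mu(\fd)Z_{\cT,\fd}(s).
\end{equation}

Suppose from now on that $\frac12\le\Re s\le2$. The functions $\Psi_{s,\fd}$ are uniformly bounded and are supported in a fixed compact subset of $W_\A$. They have level $O(\Nm\fd)$, and their derivatives of order at most $A$ are $O((|s|\,\|\rho\|_A)^A)$. In a non-zero term, $\alpha$ and $\tau$ are non-zero points of fixed lattices with $|\alpha|\ll X$ and $|\tau|\ll\sqrt Y$. Hence the integrals may be restricted to $X,Y\ge X_0$ for a fixed $X_0>0$.

\begin{lemma}\label{lem:tail}
For $\Re s>1$ the expressions \eqref{eq:ZT} and \eqref{eq:moebius} converge absolutely. For $R\ge1$ and $1+\ve\le\Re s\le2$ we have
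$$
\sum_{\Nm\fd\ge R}|Z_{\cT,\fd}(s)|\ll R^{-1/2}.
$$
\end{lemma}

\begin{proof}
Fix $X$ and $Y$, and consider a non-zero term. Suppose that a prime $\fp\mid\fd$ does not divide $\Nm_{K/k}\alpha$. Then $\fp$ divides $z$ and is coprime to $\Nm_{M/E}\xi$, so that it divides $\tau$. We can therefore write $\fd=\fd_1\fd_2\fd_3$, where
$$
\fd_1\mid\alpha,\qquad\fd_2\mid\tau,\qquad\fd_3\mid\Nm_{K/k}\alpha,\qquad\fd_3\mid\Nm_{E/k}\tau .
$$
In a fixed number field of degree $n$, a fractional ideal $\mathfrak a$ has $O(U^n/\Nm\mathfrak a)$ non-zero elements of size at most $U$, since its points are $\gg(\Nm\mathfrak a)^{1/n}$ apart.

Given $\fd_1$ and $\fd_2$, there are thus $O(X^{2d}/(\Nm\fd_1)^2)$ choices for $\alpha$. For each $\alpha$, the sum over $\xi$ and the integral over $\mathbf h$ contribute $O(X^\ve)$, as in \eqref{eq:divisor}. There are $O(X^\ve)$ ways of choosing $\fd_3$ and, above each of its prime factors, a prime of $E$ which is to divide $\tau$. There are then $O(Y^d/\Nm(\fd_2^2\fd_3))$ choices for $\tau$. On inserting the factor $(\Nm\fd/R)^{1/2}\ge1$ and summing over $\fd_1$ and $\fd_2$, we obtain a total of $O(R^{-1/2}X^{2d+\ve}Y^d)$. It remains to multiply by $(X^2Y)^{-d\Re s}$ and integrate.
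\end{proof}

Put $\Phi_{s,\fd}(\xi)=\int_{E_\A}\Psi_{s,\fd}(\xi,\tau)\dd\tau$ and $\eta_0=1/(1500d)$.

\begin{lemma}\label{lem:cont}
The function $(s-1)^rZ_{\cT,\fd}(s)$ extends holomorphically to $1-\eta_0\le\Re s\le2$, where it is $O((\Nm\fd\,|s|\,\|\rho\|_A)^A)$. Its value at $s=1$ is $\alpha^*(S)\fS(\Phi_{1,\fd})$.
\end{lemma}

\begin{proof}
Define $\Phi'_Y$, which also depends on $s$ and $\fd$, by
$$
\sum_{\tau\in E^\times}\Psi_{s,\fd}\Big(\xi,\frac\tau{\sqrt Y}\Big)=Y^d\big(\Phi_{s,\fd}(\xi)+\Phi'_Y(\xi)\big).
$$
The space $E_\infty$ has real dimension $2d$. After restoring the term $\tau=0$ and splitting into residue classes, the left hand side is made up of Riemann sums of mesh $O(\Nm\fd/\sqrt Y)$. Hence for each fixed $j$ and all $Y\ge X_0$ we have
$$
\|\Phi'_Y\|_j\ll(\Nm\fd)^A\big(|s|\,\|\rho\|_{j+1}\big)^{j+1}Y^{-1/2}.
$$

Write $X^{-2d}\cN(X;\Phi)=P_\Phi(\log X)+\mathcal E(X;\Phi)$. Then $Z_{\cT,\fd}(s)$ is the integral of
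$$
P_{\Phi_{s,\fd}}(\log X)+P_{\Phi'_Y}(\log X)+\mathcal E(X;\Phi_{s,\fd})+\mathcal E(X;\Phi'_Y)
$$
against $c_1(X^2Y)^{d(1-s)}\dd^\times X\dd^\times Y$ over $X,Y\ge X_0$. All four terms are holomorphic in $s$, since the functionals in Theorem \ref{mainN} are linear and bounded.

We evaluate the integral over $X$ explicitly in the first two terms, and the integral over $Y$ explicitly in the first and third. The remaining integrals converge absolutely for $\Re s\ge1-\eta_0$, thanks to the factors $X^{-1/700}$ and $Y^{-1/2}$. The four terms thus continue to the strip with the required bound, their only singularities being poles at $s=1$ of order at most $m+2$, $m+1$, $1$ and $0$ respectively. The coefficient of $(s-1)^{-m-2}$ is
$$
\frac{c_1\,m!}{d\,(2d)^{m+1}}\,\fS(\Phi_{1,\fd}),
$$
and we conclude by \eqref{eq:alpha}.
\end{proof}

\begin{lemma}\label{lem:Z}
There exists $\eta>0$, depending only on $d$, such that $(s-1)^rZ(s)$ extends holomorphically to $1-\eta\le\Re s\le2$, where it is $O((|s|\,\|\rho\|_A)^A)$. Its value at $s=1$ is $\alpha^*(S)\,C(\rho)$, with
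$$
C(\rho)=\sum_\cT\sum_\fd\mu(\fd)\fS(\Phi_{1,\fd}),
$$
the inner sum being taken over dyadic ranges of $\Nm\fd$.
\end{lemma}

\begin{proof}
For $R$ a power of $2$, put
$$
F_R(s)=\frac{(s-1)^r}{s^A}\sum_{R\le\Nm\fd<2R}\mu(\fd)Z_{\cT,\fd}(s).
$$
For a suitable value of $A$, which we now fix, Lemma \ref{lem:cont} gives $F_R(s)\ll(R\|\rho\|_A)^A$ on $1-\eta_0\le\Re s\le2$. Let $\eta=\eta_0/(16A+8)$. By Lemma \ref{lem:tail} we have $F_R(s)\ll R^{-1/2}$ for $1+2\eta\le\Re s\le2$.

We apply the three lines theorem between $\Re s=1-\eta_0$ and $\Re s=1+2\eta$. For $\Re s\ge1-2\eta$ the left hand line has weight at most $4\eta/\eta_0=1/(4A+2)$. Hence $F_R(s)\ll\|\rho\|_A^AR^{-1/4}$ for $1-2\eta\le\Re s\le2$. The lemma follows on summing over $R$ and $\cT$.
\end{proof}

\section{Concluding steps}

Let $N_\rho(B)$ be the counting function for the height $H_\rho$. Define a polynomial $P_\rho$ by requiring that $BP_\rho(\log B)$ be the residue of $Z(s)B^s/s$ at $s=1$. It has degree at most $r-1$, and its coefficient of degree $r-1$ is $\alpha^*(S)C(\rho)/(r-1)!$.

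\begin{lemma}\label{lem:smooth}
There exists $\delta_1>0$, depending only on $d$, such that for $B\ge2$ we have
$$
N_\rho(B)=BP_\rho(\log B)+O\big(\|\rho\|_A^AB^{1-\delta_1}\big).
$$
\end{lemma}

\begin{proof}
Given $0<\vartheta\le\frac12$, choose smooth functions $w_\pm$ on $[0,\infty)$ with
$$
\mathbf 1_{[0,1-\vartheta]}\le w_-\le\mathbf 1_{[0,1]}\le w_+\le\mathbf 1_{[0,1+\vartheta]},\qquad w_\pm^{(j)}\ll_j\vartheta^{-j}.
$$
For $\frac12\le\Re s\le2$ their Mellin transforms are $O_j((\vartheta|s|)^{-j})$, and also equal $1/s+O(\vartheta)$. We apply Mellin inversion and move the contour to $\Re s=1-\eta$. By Lemma \ref{lem:Z},
$$
\sum_{x\in S^\circ(k)}w_\pm\Big(\frac{H_\rho(x)}B\Big)=BP_\rho(\log B)+O\Big(\|\rho\|_A^A\big(\vartheta B(\log B)^{r-1}+\vartheta^{-A-2}B^{1-\eta}\big)\Big).
$$
Now take $\vartheta=\frac12B^{-\eta/(A+3)}$, and recall that at most four rational points lie outside $S^\circ$.
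\end{proof}

We next pass to the given height. We have $H=e^\rho H_0$, where $\rho$ is now a Lipschitz function on the compact manifold $S(k_\infty)$. By mollifying we find, for each $j\ge1$, a smooth function $\rho_j$ with $|\rho_j-\rho|\le2^{-j}$ and $\|\rho_j\|_A\ll2^{jA}$. Write $N_j$ and $P_j$ for $N_{\rho_j}$ and $P_{\rho_j}$. By Lemma \ref{lem:smooth} there is a constant $A_1\ge1$, depending only on $d$, such that
$$
N_j(B)=BP_j(\log B)+O(2^{-j}B)\qquad(\log B\ge A_1j).
$$

We have $N_j(B)\le N_1(3B)\ll B(\log B)^{r-1}$, uniformly in $j$. Hence $P_j(u)\ll j^{r-1}$ for $A_1j\le u\le2A_1j$. All norms on the space of polynomials of degree less than $r$ are equivalent, so the coefficient of $u^l$ in $P_j$ is $O(j^{r-1-l})$. In particular $P_j(u)$ and $P_j'(u)$ are $O(u^{r-1})$ for $u\ge A_1j$. Since
$$
N_j\big(\exp(-2^{-j})B\big)\le N(B)\le N_j\big(\exp(2^{-j})B\big),
$$
we deduce that
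\begin{equation}\label{eq:Nj}
N(B)=BP_j(\log B)+O\big(2^{-j}B(\log B)^{r-1}\big)\qquad(\log B\ge2A_1j).
\end{equation}

Compare \eqref{eq:Nj} for $j$ and $j+1$ in the range $4A_1j\le\log B\le8A_1j$. This shows that the coefficients of $P_{j+1}-P_j$ are $O(2^{-j}j^{r-1})$. So $P_j$ tends to a polynomial $P$, and the coefficients of $P-P_j$ obey the same bound. Taking $j=\lfloor(\log B)/(2A_1)\rfloor$ in \eqref{eq:Nj}, we obtain
$$
N(B)=BP(\log B)+O(B^{1-\delta}),\qquad\delta=\frac1{4A_1}.
$$

It remains to identify the leading coefficient of $P$. For this we evaluate $C(\rho)$ when $\rho$ is smooth. Fix $\cT$. For $v\notin\Sigma$ put
$$
\fS_v=\int_{V_v}\int_{W(\oo_v)}\psi_K(xQ(\xi))\dd y\dd x,
$$
and let $\fS_v^*$ be the same integral with $\cU(\oo_v)$ in place of $W(\oo_v)$. Let $\fS_\Sigma$ be the corresponding integral at the places of $\Sigma$, weighted by $\Psi_{1,\Sigma}$. Then
$$
\fS(\Phi_{1,\fd})=\fS_\Sigma\prod_{v\mid\fd}(\fS_v-\fS_v^*)\prod_{v\notin\Sigma,\ v\nmid\fd}\fS_v .
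$$

For $x=u+u'\theta$ we have $\ell(xQ(\xi))=uQ_0+u'Q_1$. The map $(Q_0,Q_1)$ is a submersion on the support of $\Psi_{1,\Sigma}$. By Fourier inversion, $\fS_\Sigma$ is therefore the integral of $\Psi_{1,\Sigma}$ over $\prod_{v\in\Sigma}\cT(k_v)$ with respect to the Leray measure. Likewise, orthogonality and Hensel's lemma give $\fS_v^*=\vol\cT(\oo_v)$, which is $1+O(q_v^{-2})$ by \eqref{eq:volT}. The inner integral in $\fS_v$ is a normalised Gauss sum for a unimodular binary form over $K_v$. It equals $1$ when $x$ is integral, and it has modulus $D_v(x)^{-1}$ in general. Thus $\fS_v=1+O(q_v^{-2})$ by Lemma \ref{lem:int}(1).

It follows that the sum over $\fd$ converges absolutely, and that
$$
\sum_\fd\mu(\fd)\fS(\Phi_{1,\fd})=\fS_\Sigma\prod_{v\notin\Sigma}\fS_v^*=\int_{\cT(\A)}\Psi_1\,|\varpi|=\Tam(T)\int_{\pi(\cT(\A))}e^{-\rho}\dd\omega_{H_0},
$$
by Lemma \ref{lem:unfold}(2). The sets $\pi(\cT(\A))$ lie in $S(\A)^{\Br}$ and cover it exactly $\#\Sha^1(k,T)$ times. Summing over $\cT$ and using \eqref{eq:ono}, we arrive at
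$$
C(\rho)=\#H^1(k,\Pic\overline S)\int_{S(\A)^{\Br}}e^{-\rho}\dd\omega_{H_0}.
$$

We apply this to $\rho_j$ and let $j\to\infty$. The integrals tend to $\omega_H(S(\A)^{\Br})$, since multiplying the height by $e^\rho$ multiplies the Tamagawa measure by $e^{-\rho}$. The coefficient of degree $r-1$ in $P$ is therefore the constant $c_S$ in \eqref{eq:peyre}, and Theorem \ref{main} is proved.

\end{document}
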